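# Nonlocality of sharp-interface limits in nonlinear elasticity

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Diffuse-interface models for solid-solid phase transitions are based on functionals of the type

$$I_\varepsilon[u,\Omega]:=\int_\Omega \frac1\varepsilon W(\nabla u)+\varepsilon|\nabla^2u|^2,\qquad u:\Omega\subset\mathbb R^n\to\mathbb R^n,\tag{1.1}$$

where $W$ is frame indifferent, i.e., $W(RF)=W(F)$ for $R\in SO(n)$, and

$$\frac1c\,\mathrm{dist}^2(F,K)\le W(F)\le c\,\mathrm{dist}^2(F,K),\qquad K:=SO(n)U_1\cup\dots\cup SO(n)U_l,\tag{1.2}$$

see, e.g., [4]. If $\nabla u$ is replaced by an unconstrained field and $K$ by a finite set, the $\Gamma$-limit as $\varepsilon\to0$ is an integral over the interfaces [16, 3]. The same has long been expected of (1.1).

Conti, Fonseca and Leoni [6] confirmed this expectation for two wells without frame indifference, under structural assumptions on $W$. Conti and Schweizer [7, 8] treated two frame-indifferent wells in two dimensions. Their main tool is a rigidity estimate, which allows optimal sequences for different interfaces to be glued together. Chermisi and Conti [5] and Jerrard and Lorent [13] extended such estimates to several wells and to all dimensions. Davoli and Friedrich [10] obtained $\Gamma$-convergence in all dimensions for two wells with one rank-one connection, after adding an anisotropic penalization. We refer to [9] for recent developments.

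For general wells two bounds are known. Let

$$I'[u,\Omega]:=\inf\Big\{\liminf_{j\to\infty}I_{\varepsilon_j}[u_j,\Omega]:\ \varepsilon_j\to0,\ u_j\to u\text{ in }L^1\Big\}$$

be the lower $\Gamma$-limit. Let $A,B\in K$ with $A-B=a\otimes\nu$, and let $Q_\nu$ be a centered unit cube with two faces normal to $\nu$. One defines $k^*(A,B,\nu):=I'[u,Q_\nu]$, where $\nabla u=A$ for $p\cdot\nu>0$ and $\nabla u=B$ for $p\cdot\nu<0$. One defines $k^{\rm per}(A,B,\nu)$ as the infimum of $I_\varepsilon[u,Q_\nu]$ over $\varepsilon>0$ and over all $u\in C^2$ whose gradient is 1-periodic in the tangential directions and equals $A$ for $p\cdot\nu\ge1/2$ and $B$ for $p\cdot\nu\le-1/2$.

Poliakovsky [17, 18] proved that for $\nabla u\in BV$ the integral of $k^*$ over the jump set $J_{\nabla u}$ is a lower bound, and the integral of $k^{\rm per}$ an upper bound. For a class of functionals containing (1.1) he conjectured that the first integral is the $\Gamma$-limit, and asked whether $k^*=k^{\rm per}$ [17, Section 1].

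We show that both statements are false, and that in general no surface energy describes the limit of (1.1).

**Theorem 1.1.** *Let $n\ge13$. There are $U_1,\dots,U_l\in\mathbb R^{n\times n}$ with determinant one and a frame-indifferent $W\in C^\infty(\mathbb R^{n\times n})$ obeying (1.2) such that the following holds for every bounded Lipschitz domain $\Omega\subset\mathbb R^n$.*

*(i) $U_1-U_2=a\otimes\nu$ for some $a,\nu$, and $k^*(U_1,U_2,\nu)<k^{\rm per}(U_1,U_2,\nu)$.*

*(ii) There is a piecewise affine map $u_*$ with $\nabla u_*\in K$ and*

$$I'[u_*,\Omega]>\int_{J_{\nabla u_*}\cap\Omega}k^*(\nabla u_*^+,\nabla u_*^-,\nu)\,d\mathcal H^{n-1}.$$

*(iii) There is no function $k$ such that $I'[u,\Omega]=\int_{J_{\nabla u}\cap\Omega}k(\nabla u^+,\nabla u^-,\nu)\,d\mathcal H^{n-1}$ for all piecewise affine $u$ with $\nabla u\in K$. In particular, $I_\varepsilon$ does not $\Gamma$-converge to a functional of this form.*

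The underlying geometry is three-dimensional. The other ten variables are needed only for frame indifference.

**Theorem 1.2.** *There are a finite set $\mathcal A\subset\mathbb R^{10\times3}$ and a smooth $W$ comparable to $\mathrm{dist}^2(\cdot,\mathcal A)$ such that (i)–(iii) hold for maps $\Omega\subset\mathbb R^3\to\mathbb R^{10}$, with $\mathcal A$ in place of $K$.*

The example rests on an interface which lowers its energy by emitting stress-free needles. Away from the interface the needles merge four at a time, and each merger multiplies their diameter by a factor $\lambda<2$ (Section 2). Their total area is therefore summable, and no trace of them remains in the bulk as $\varepsilon\to0$ (Section 3).

The main task is to prove that no competitor can avoid the needles. We measure them by a null Lagrangian $\mu$ which is nonnegative on the wells. An almost optimal interface forces $\int\mu\ge\varepsilon^{1/10}$ (Section 4). If the interface is enclosed by other interfaces which needles cannot cross, then instead $\int\mu\le C\varepsilon^{1/8}$ (Section 5). Hence the interfaces cannot all be optimal at once. In both estimates the control of rotations starts from the segment rigidity of [5].

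We stress that the wells are designed for the purpose. The frame-indifferent case with $3\le n\le12$ is not settled here, and in particular neither is the three-well problem in three dimensions.

## 2 Branching needles

We write points of $\mathbb R^8$ as $z=(v,a,b,\tilde a,\tilde b)$, with $v,a,\tilde a\in\mathbb R^2$ and $b,\tilde b\in\mathbb R$. Consider the $\mathbb R^2$-valued 2-form $\omega:=da\wedge db+d\tilde a\wedge d\tilde b$ and the 3-forms

$$\mu:=dv_1\wedge\omega_1+dv_2\wedge\omega_2,\qquad \Theta_\xi:=(\xi\cdot dz)\wedge(\xi_v\cdot\omega),\quad\xi\in\mathbb R^8 .$$

Their values on the columns of $G\in\mathbb R^{8\times3}$ are denoted by $\mu(G)$ and $\Theta_\xi(G)$. These are combinations of $3\times3$ minors. They vanish if $\operatorname{rank}G\le2$ and are affine on rank-one lines. We call $G$ *admissible* if

$$\sigma\,\Theta_\xi(G)\le|\xi|^2\mu(G)\quad\text{for all }\xi\in\mathbb R^8,\qquad\sigma:=0.995.\tag{2.1}$$

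Taking $\xi_v=0$ shows that this implies $\mu(G)\ge0$.

One should think of $\omega$ as a flux with vector-valued charge. Condition (2.1) says roughly that, along the flux, $v$ moves almost in the direction of the charge. Since $\sigma<1$, slightly different charges can be brought together. Their sum is shorter than the sum of their lengths, and this saves cross-section.

**Proposition 2.1.** *There are $\lambda\in(1,2)$ and piecewise affine maps $\psi:\mathbb R^2\to\mathbb R^8$ and $\Psi_0,\Psi_1:\mathbb R^2\times[0,1]\to\mathbb R^8$ such that $\nabla\Psi_0$ and $\nabla\Psi_1$ are admissible, $\mu(\nabla\Psi_0)>0$ on a nonempty open set, and*

$$\Psi_0(\cdot,0)=0,\quad\Psi_0(\cdot,1)=\psi,\quad\Psi_1(\cdot,0)=\sum_{\pm,\pm}\psi\big(\cdot-(\pm\tfrac12,\pm\tfrac12)\big),\quad\Psi_1(\cdot,1)=\lambda\psi(\cdot/\lambda).$$

*The maps $\psi$ and $\Psi_0(\cdot,t)$ are supported in $[-\frac12,\frac12]^2$, and $\Psi_1(\cdot,t)$ in $[-1,1]^2$.*

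*Proof.* We first work with integer polyhedral chains. An oriented 3-simplex in $\mathbb R^8$ is *good* if either $\omega$ vanishes on it, or the matrix $(dv_k\wedge\omega_l)_{kl}$ takes on it a value $\zeta\otimes q$ with $\zeta\cdot q>\sigma|\zeta||q|$. For 3-chains we write $Y\prec Y'$ if $\partial Y'-\partial Y$ is the boundary of a sum of good simplices. This relation is transitive and additive.

*Step 1.* For $v\in\mathbb R^2$ and piecewise affine $D:[0,1]^2\to\mathbb R^6$ set $Y(v,D):=[-v,v]\times D_\#[0,1]^2$. Let $H(s_1,s_2,t)$ be a piecewise affine homotopy from $D$ to $D'$. Assume that $H^*\omega$ vanishes on $\partial[0,1]^2\times[0,1]$, and that the charge $q:=H^*\omega(\partial_{s_1},\partial_{s_2})$ obeys

$$(v'-v)\cdot q>\sigma|v'-v||q|\quad\text{a.e.}\tag{2.2}$$

We claim that $Y(v,D)\prec Y(v',D')$.

Let $V(\tau,t)$ be piecewise affine on $[-1,1]\times[0,1]$ and equal to $\tau(v+t(v'-v))$ on the boundary. The image of $[-1,1]\times[0,1]^3$ under $(V,H)$ has boundary $P^++P^--N-(Y(v',D')-Y(v,D))$. Here $P^\pm$ comes from $\tau=\pm1$, and $N$ from $s\in\partial[0,1]^2$. On $N$ we have $\omega=0$. On both $P^\pm$ the matrix $(dv_k\wedge\omega_l)$ is a positive multiple of $(v'-v)\otimes q$, since on $P^-$ the signs of $dv$ and of the orientation are both reversed. Taking the boundary once more proves the claim.

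*Step 2.* We give two such homotopies. For $l>0$ let $D_{c,q,l}(s):=(c+s_1q,s_2l,0,0)$.

(A) Let $lq=l'q'$, and write $D_{c,q,l}=(a,b,0,0)$ and $D_{c',q',l'}=(a',b',0,0)$. Deform

$$(a,b,0,0)\to(a,b,a',0)\to(a,0,a',b')\to(0,0,a',b'),$$

keeping $b/l+\tilde b/l'=s_2$ during the second move. Three moves of the same kind lead on to $(a',b',0,0)$. Throughout, $H^*\omega=lq\,ds_1\wedge ds_2$.

(B) Let $D=(a(s_1),s_2,0,0)$, with $a$ a polygonal path. Deform $a$ into its chord with fixed endpoints, interpolating on a triangulation of the $(s_1,t)$ square whose vertices lie on $t\in\{0,1\}$. Then $H^*\omega$ vanishes on the lateral boundary, and each value of the charge is a derivative of the path or of the chord.

*Step 3.* For large $J$ let $\nu_j:=(\cos\frac{2\pi j}J,\sin\frac{2\pi j}J)$, $j\in\mathbb Z/J\mathbb Z$, and $\lambda^2:=4\cos\frac{2\pi}J$. Then $2\nu_{j-1}+2\nu_{j+1}=\lambda^2\nu_j$. Set $Y_j:=Y(\nu_j,D_{0,\nu_j,1})$ and $Y:=\sum_jY_j$. We transform $2Y_{j-1}+2Y_{j+1}$ in three stages.

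- By (A), translate the four rectangles so that they form a zigzag starting at $a=0$, while $v$ moves to $\frac54\nu_j$.
- By (B), straighten the zigzag to $D_{0,\lambda^2\nu_j,1}$, while $v$ moves to $\frac32\nu_j$.
- By (A), pass to $D_{0,\lambda\nu_j,\lambda}$, while $v$ moves to $\lambda\nu_j$.

All increments of $v$ and all charges form an angle $O(1/J)$ with $\nu_j$, so (2.2) holds. Summing over $j$ gives $4Y\prec\lambda_\#Y$, where $\lambda_\#$ denotes dilation. Thus the cycle $\Sigma:=\partial Y$ and the cycle $\lambda_\#\Sigma-4\Sigma$ both bound sums of good simplices, and $\mu>0$ on $Y$.

We now multiply the last six coordinates by a small $\epsilon>0$. On a good simplex of the second type this gives $\mu=\epsilon^2\zeta\cdot q$ and $\Theta_\xi\le\epsilon^2|\xi|^2(|\zeta||q|+C\epsilon)$. Hence all of the finitely many simplices involved obey (2.1).

*Step 4.* We pass from chains to maps. Let $X$ be the 2-skeleton of a triangulation of a large cube in $\mathbb R^8$, chosen to contain $0$ and all two-dimensional polyhedra under consideration. It is simply connected, so by the Hurewicz theorem $\pi_2(X)$ is the group of its 2-cycles. In particular $\Sigma=\psi_\#\mathbb R^2$ for a piecewise affine $\psi$ supported in the unit square.

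Suppose that $\psi_0,\psi_1$ are supported in a square $Q$, and that $\psi_{1\#}Q-\psi_{0\#}Q=\partial\sum_i\Delta_i$. Pick disjoint tetrahedra $T_i$ inside $Q\times(0,1)$, and map $T_i$ onto $\Delta_i$ affinely, preserving orientation. Prescribe $\psi_0$, $\psi_1$ and $0$ on the bottom, top and sides of $Q\times[0,1]$.

The only obstruction to extending these data to a map of $(Q\times[0,1])\setminus\bigcup T_i$ into $X$ is their total class in $\pi_2(X)$, which is zero [12, Sections 4.2, 4.3]. By relative simplicial approximation [19] the extension can be taken piecewise affine. Its gradient has rank at most two and is therefore admissible. This yields $\Psi_0$ and $\Psi_1$. □

## 3 The energy density

Let $m:=n-3$ and write $p=(x,y)\in\mathbb R^3\times\mathbb R^m$. The first ten components of a vector in $\mathbb R^m$ are called $(z,g,h)\in\mathbb R^8\times\mathbb R\times\mathbb R$; the others vanish in our constructions. The corresponding rows of $G\in\mathbb R^{m\times3}$ are $G_z,G_g,G_h$, and $\mu(G):=\mu(G_z)$. We set

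$$U(G):=\begin{pmatrix}\mathrm{Id}&0\\G&\mathrm{Id}\end{pmatrix},$$

so that $(x,y+w(x))$ has gradient $U(\nabla w)$. Let $S(F)$ be the lower left block of $F^TF$, and $D(F)$ the pair of diagonal blocks. Then $S(RU(G))=G$. The relevant interface is

$$u_0(p):=(x,\,y+\beta|x_3|e_g),\qquad G^\pm:=\pm\beta\,e_g\otimes e_3,\qquad U^\pm:=U(G^\pm),$$

with $\beta>0$ small. The wells come from two piecewise affine maps.

*The forest.* Let $d\ge2$. Place a copy of $\Psi_0$ above the center of each square of the grid $d\mathbb Z^2$, and set $z=0$ below. Suppose that at some height $z$ consists of copies of $\lambda^j\psi(\cdot/\lambda^j)$ at the centers of the squares of $2^jd\mathbb Z^2$. As $x_3$ increases, translate them with velocities $(\pm1,\pm1)$ towards the centers of the squares of $2^{j+1}d\mathbb Z^2$, until they touch. Then insert copies of $\lambda^j\Psi_1(\cdot/\lambda^j)$, and repeat.

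The resulting $z:\mathbb R^3\to\mathbb R^8$ grows sublinearly. Its gradient takes finitely many values, which are admissible and independent of $d$. In a centered cube of side $\ell\ge d$ its jump set has area at most

$$c\sum_j\Big(\frac{\ell}{2^jd}\Big)^2\lambda^j\,2^jd\le\frac cd\,\ell^2.\tag{3.1}$$

After a vertical translation, $\mu(\nabla z)>0$ near $(B'+d\mathbb Z^2)\times\{0\}$ for some closed disc $B'$. Choose a rational direction $\tau\in\mathbb R^2\times\{0\}$ such that every horizontal line parallel to $\tau$ meets the interior of $B'+d\mathbb Z^2$. There is a periodic piecewise affine $\vartheta\ge1$ on $\mathbb R^2$ with $\partial_\tau\vartheta\ge1$ outside $B'+d\mathbb Z^2$. Indeed, let $b\ge0$ be smooth, periodic and positive exactly in the open discs, and let $\bar b$ be its average along those lines. Solve $\partial_\tau\vartheta=2(1-b/\bar b)$, interpolate, and add a constant. We set

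$$g:=\beta\max\{|x_3|,\delta\vartheta(x_1,x_2)\},\qquad w_{\rm f}:=(z,g,0).$$

Here $\delta>0$ is so small that $\delta|\nabla\vartheta|\le\beta$, that $\mu(\nabla z)>0$ in the part of the layer $\{|x_3|<\delta\vartheta\}$ over the discs, and that the vertical jump faces of $\nabla g$ have area at most $\beta$ per unit horizontal area.

*The cage.* Let $T$ be a tetrahedron with $0$ in its interior. Triangulate $2T\setminus T$ without new vertices. Let $\Pi$ be $0$ on $T$, the identity outside $2T$, and the affine interpolation in between. Then $\det\nabla\Pi\ge0$.

Fix an admissible $G^0$ with $\mu(G^0)>0$. Choose compactly supported piecewise affine $g_*,h_*$ such that $g_*=|x_3|$ on $2T$, $h_*=0$ outside $T$, and $h_*=1$ near $0$. We set

$$w_*:=(G^0\Pi,\ \beta g_*,\ h_*).$$

*The wells.* Let $\mathcal A$ be the finite set of values of $\nabla w_{\rm f}$ and $\nabla w_*$. Let $\mathcal C$ be the union of $\mathcal A$ and of the rank-one segments joining the two values of $\nabla w_{\rm f}$ across each face. Put

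$$K:=SO(n)U(\mathcal A),\qquad\hat K:=SO(n)U(\mathcal C).$$

For large $\Lambda$, every $G\in\mathcal C$ satisfies

$$G_z\text{ is admissible},\qquad G_z=0\ \text{ or }\ G_h=0,\tag{3.2}$$

$$\Lambda\mu(G)+G_g\tau\ge\delta\,(\beta-|G_ge_3|)_+.\tag{3.3}$$

For $G\in\mathcal A$ this holds by construction. On the segments $G_ge_3$ stays in $[0,\beta]$ or in $[-\beta,0]$, so both sides of (2.1) and (3.3) are affine there.

From now on $c$ denotes *universal* constants, which may depend on $n$ and on the maps fixed above, but not on $\beta,d,\vartheta,\delta$ or on the parameters $r,M$ below. All $G\in\mathcal A$ obey $|G|\le c$, and for a universal $c_0>0$

$$|(G_z,G_h)|<c_0\quad\Longrightarrow\quad(G_z,G_h)=0,\ \text{ and }\ G=G^\pm\text{ or }G_ge_3=0.\tag{3.4}$$

*The density.* Fix a smooth nonincreasing $f$ with $f=1$ on $[0,1]$ and $f=0$ on $[2,\infty)$. For $G\in\mathcal A$ let

$$\Phi_G(F):=f\big(|S(F)-G|/r\big)\,f\big(|D(F)-D(U(G))|/r\big)$$

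if $\det F>0$, and $\Phi_G(F):=0$ otherwise. We take $r$ much smaller than $\beta$, $c_0$ and the distances between the wells. Then $\mathrm{dist}(F,K)=\mathrm{dist}(F,SO(n)U(G))\le cr$ on $\operatorname{supp}\Phi_G$. Define $V\ge1$ and $W$ by

$$2\sqrt{V(G)}:=2+\frac1r\sum_\pm\Big[|f'|\Big(\frac{|G-G^\pm|}r\Big)+\sqrt\beta\,f\Big(\frac{|G-G^\pm|}{2r}\Big)\Big],$$

$$W(F):=\min\big\{M\,\mathrm{dist}^2(F,K),\ V(S(F))+M\,\mathrm{dist}^2(F,\hat K)\big\}.$$

The number $M$ is large and is chosen last. Constants $C$ may depend on all other parameters, but not on $M$ or $\varepsilon$. The density $W$ is continuous and frame indifferent, and will be smoothed at the end. It obeys (1.2), with a universal constant in the lower bound, and

$$W\ge M\,\mathrm{dist}^2(\cdot,\hat K),\qquad W\ge\min\{M\,\mathrm{dist}^2(\cdot,K),1\},\qquad\mathrm{dist}(\cdot,K)\le cW+\sqrt{W/M}.\tag{3.5}$$

**Proposition 3.1.** *One has $k^*(U^+,U^-,e_3)\le2+c(\sqrt\beta+1/d)$. The bound is realized by maps of the form $(x,y+w(x))$.*

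*Proof.* Consider a face of $w_{\rm f}$ with gradients $G,G'$. Since $W\circ U\le V$ on $[G,G']$, the one-dimensional transition with speed $\sqrt V/\varepsilon$ costs at most $\int_{[G,G']}2\sqrt V$ per unit area. After a translation it agrees with $w_{\rm f}$ at distance $C\varepsilon$ from the face.

Mollification of $w_{\rm f}$ on scale $\varepsilon$ with an even kernel has the same property, and has bounded energy per area. Interpolate between the two with a cutoff compactly supported in the face. Letting first $\varepsilon\to0$ and then the cutoffs increase to $1$, we can charge each face the cost $\int_{[G,G']}2\sqrt V$.

This cost is always at most $c$. On the two sheets $|x_3|=\delta\vartheta$, outside an area fraction $c/d^2$, the segment starts at $G^\pm$ and has length at most $2\beta$. There the cost is at most $1+c\sqrt\beta$. By (3.1) the total cost per unit area is at most $2+c(\sqrt\beta+1/d)$. Since $w_{\rm f}(\ell x)/\ell\to\beta|x_3|e_g$ locally uniformly as $\ell\to\infty$, a diagonal sequence gives the result. □

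We now prepare the lower bounds with three lemmas. By density it suffices to consider $C^2$ competitors. Fix Borel maps $F\mapsto G(F)\in\mathcal C$ and $F\mapsto R(F)\in SO(n)$ such that $RU(G)$ is a point of $\hat K$ closest to $F$. For a deformation $u$ we write $G=G(\nabla u)$, $R=R(\nabla u)$ and

$$\mu[u]:=\mu(G(\nabla u))\ge0 .$$

Fix also a smooth compactly supported map $P$ which equals $G$ near $SO(n)U(G)$, for each $G\in\mathcal A$. Then

$$|\nabla P|\le C\sqrt W,\qquad|P(F)-G(F)|^2\le CW(F).\tag{3.6}$$

On a cube or a ball, Lipschitz truncation [11, Proposition A.1] at a universal level $c'$ gives $\tilde u$ with $\operatorname{Lip}\tilde u\le c$ and $|\{u\ne\tilde u\}|+\int|\nabla u-\nabla\tilde u|^2\le c\int_{|\nabla u|>c'}|\nabla u|^2$. By (3.5),

$$|\{u\ne\tilde u\}|+\int\gamma^2\le\frac cM\int W(\nabla u),\qquad\gamma:=|\nabla\tilde u-RU(G)|.\tag{3.7}$$

**Lemma 3.2.** *If $u_j\to(x,y+w(x))$ in $L^1$, $\varepsilon_j\to0$, and $I_{\varepsilon_j}[u_j]$ is bounded, then $\mathrm{dist}(\nabla u_j,SO(n)U(\nabla w))\to0$ in $L^2$.*

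*Proof.* In each $y$-direction, $\partial_\alpha u_j\rightharpoonup e_\alpha$ and $|\partial_\alpha u_j|\to1$ in $L^2$, so the convergence is strong. Hence $S(\nabla u_j)\to\nabla w$ in distributions. Further, $S(\nabla u_j)-P(\nabla u_j)\to0$ in $L^1$, and $P(\nabla u_j)$ is bounded in $BV$ by (3.6). Thus $P(\nabla u_j)\to\nabla w$ in $L^1$. Since $\mathrm{dist}(\nabla u_j,K)\to0$ in $L^2$, the assertion follows. □

In the next two lemmas $\varepsilon=1$ and $E:=W(\nabla u)+|\nabla^2u|^2$. The first shows that leaving $U^-$ and entering $U^+$ each cost almost $1$. The usual pointwise estimate loses a factor $\sqrt2$ for shears. We recover it by adding a divergence, in the spirit of Jin and Kohn [14].

Let $\mathcal R$ be the set of $F$ with $\det F>0$ for which $\max\{|S(F)-G^\pm|,|D(F)-D(U^\pm)|\}\in[r,2r]$ for one of the signs. Let $E_{\mathcal R}:=E\,1_{\mathcal R}(\nabla u)$, and let $\rho$ be a standard mollifier supported in the unit ball.

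**Lemma 3.3.** *For small $\beta$ and large $M$ one has $|\nabla\Phi_{G^\pm}|\le c\sqrt W$. Further, $\zeta:=(\Phi_{G^+}-\Phi_{G^-})(\nabla u)$ satisfies*

$$|\nabla(\zeta*\rho)|\le\bar E:=E_{\mathcal R}*(\rho+c\beta|\nabla\rho|).$$

*Proof.* Let $i,k$ denote $x$-directions and $\alpha,\alpha'$ denote $y$-directions, and write derivatives of $u$ as subscripts. Since $S_{\alpha i}=u_\alpha\cdot u_i$,

$$\begin{aligned}\partial_kS_{\alpha i}-\tfrac12\partial_\alpha(u_i\cdot u_k)&=u_\alpha\cdot u_{ik}+\tfrac12(u_i\cdot u_{\alpha k}-u_k\cdot u_{\alpha i}),\\ \partial_{\alpha'}S_{\alpha i}-\tfrac12\partial_i(u_\alpha\cdot u_{\alpha'})&=u_i\cdot u_{\alpha\alpha'}+\tfrac12(u_\alpha\cdot u_{i\alpha'}-u_{\alpha'}\cdot u_{i\alpha}).\end{aligned}$$

Symmetric and antisymmetric parts are orthogonal. Hence the right-hand sides together have norm at most $|\nabla u^T\nabla^2u|$, which on $\mathcal R$ is at most $(1+c\beta)|\nabla^2u|$.

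The terms subtracted on the left are derivatives of $\pi:=D(\nabla u)-D(U^\pm)$. Regard $\Phi=\Phi_{G^\pm}$ as a function of $S$ and $\pi$. The product rule gives a matrix field $\Xi$ with $|\Xi|\le c|\pi|/r$ and

$$|\nabla\zeta-\operatorname{div}\Xi|\le\big[(1+c\beta)|\partial_S\Phi|+c|\partial_\pi\Phi|+c|\pi|/r^2\big]\,|\nabla^2u|.$$

Both $\Xi$ and the left-hand side vanish where $\nabla u\notin\mathcal R$.

On $\mathcal R$ we have $\mathrm{dist}(\cdot,K)\ge r/c$, so $W\ge V\circ S$ for large $M$. If $\mathrm{dist}(\nabla u,\hat K)\le\beta r$, then $|\pi|\le c\beta r$. In this case $\partial_\pi\Phi=0$, and the bracket is at most $(|f'|+c\beta)/r\le2\sqrt V$. Otherwise $W\ge M\beta^2r^2$, which is as large as we wish. In both cases

$$|\nabla\Phi|\le c\sqrt W,\qquad|\Xi|\le c\beta W,\qquad|\nabla\zeta-\operatorname{div}\Xi|\le2\sqrt W|\nabla^2u|\le E.$$

Convolution with $\rho$ completes the proof. □

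**Lemma 3.4.** *There is a universal $\kappa>0$ such that for each $\theta>0$ and $G\in\mathcal A$ there is $\eta_1>0$ with the following property. If $s\ge1$ and*

$$s^{-n}\int_{B_s}\big(1-\Phi_G(\nabla u)\big)+s^{1-n}\int_{B_s}E\le\eta_1,$$

*then there is an affine map $A$ with $\nabla A\in O(n)U(G)$ such that $|u-A|\le C(1+\sqrt{s/M})$ on all but a fraction $\theta$ of $B_{\kappa s}$. For $G=G^\pm$, the number $\eta_1$ depends only on $\theta$ and on universal constants.*

*Proof.* We use the segment rigidity of Chermisi and Conti [5, Proposition 2.1] in the following form.

> Let $\alpha\in(0,1/8)$ and $\theta',\bar c>0$. There are $\eta',c'>0$, depending only on these numbers and on $n$, with the following property. Let $\phi$ be locally Lipschitz with $\phi(F)\ge\bar c\min\{\mathrm{dist}^2(F,SO(n)),|F|+1\}$. Let $|p_0-q_0|=1$, and let $u$ be $C^1$ on an open convex set containing $B(p_0,2\alpha)\cup B(q_0,2\alpha)$, with $\int\phi(\nabla u)+|D\phi(\nabla u)|\le\eta'$. Then all but a fraction $\theta'$ of the pairs $(p,q)\in B(p_0,\alpha)\times B(q_0,\alpha)$ obey
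> $$\big||u(p)-u(q)|-|p-q|\big|\le c'\int_{\{\phi(\nabla u)\le1\}}\mathrm{dist}(\nabla u,SO(n)).$$

In [5] the last integral is written over the whole domain. The proof there, taken with one well and $\phi_0\le1$, evaluates the integrand only outside the exceptional set of its Step 2, where $\phi(\nabla u)\le\phi_0$. It therefore gives the form above without change.

Let $d_G:=\mathrm{dist}(\cdot,SO(n)U(G))$. After scaling and the change of variables $U(G)$, we apply this result with

$$\phi:=2(1-\Phi_G)+\min\{d_G^2,r^2\}+(|F|-c)_+.$$

The constant $\bar c$ is universal, $\phi\le c(1-\Phi_G+W)$, and $d_G=\mathrm{dist}(\cdot,K)$ on $\{\phi\le1\}$. Moreover $|\nabla\phi|\le C\sqrt W$, with a universal constant if $G=G^\pm$. By (3.5) the error in the lengths is at most $Cs^{1-n}\int\mathrm{dist}(\nabla u,K)\le C(1+\sqrt{s/M})$.

Take small balls around the vertices and the center of a regular simplex, and apply the estimate to each pair of balls. By Fubini's theorem we can pick one point near each vertex so that, up to this error, $u$ preserves their mutual distances and their distances to most points of the central ball. By [5, Lemma 3.3], $u$ agrees with an isometry on these $n+1$ points, up to an error of the same order. Finally, a point is an affine function of its squared distances to $n+1$ affinely independent points. □

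## 4 Growth of the needles

We show here that every almost optimal interface behaves like the forest. By Lemma 3.3 almost no energy is left for additional interfaces, so the material is rigid in cones above and below most points of the transition layer. By (3.3) the layer must then contain a certain amount of $\mu$, since otherwise $g$ would drift in the direction $\tau$.

Finally, (2.1) gives a monotonicity formula in the target, of the kind used for varifolds [1]. It forces the amount of $\mu$ to grow from each scale to the next. The thickness of the layer is unknown, and the estimates have to be uniform in it.

**Proposition 4.1.** *There is a universal $\eta\in(0,1)$ such that for $\beta\le\eta$ and large $M$ the following holds. Let $Q=(-\frac12,\frac12)^n$, $\varepsilon_j\to0$, $u_j\to u_0$ in $L^1(Q)$ and $I_{\varepsilon_j}[u_j,Q]\le2+\eta$. Then for large $j$*

$$\int_Q\mu[u_j]\ge\varepsilon_j^{1/10}.$$

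*Proof.* We drop the index $j$ and rescale to $\varepsilon=1$, so that the cube has side $L=1/\varepsilon_j$. We call $p'=(x_1,x_2,y)$ the horizontal variables, and write $\bar\zeta:=\zeta*\rho$.

*Step 1.* We select good vertical lines.

By Lemma 3.2 there is $L_1\in(L/4,L/3)$ such that the mean of $|\bar\zeta\mp1|$ on $\{x_3=\pm L_1\}$ tends to zero. All integrals in $x_3$ are taken over $(-L_1,L_1)$. Then $\int\partial_3\bar\zeta=(2-o(1))L^{n-1}$, and hence

$$\int(\bar E-\partial_3\bar\zeta)+(E-E_{\mathcal R})\le c\eta L^{n-1}.$$

By Lemma 3.3 both terms are nonnegative and $|\nabla'\bar\zeta|^2\le2\bar E(\bar E-\partial_3\bar\zeta)$. With (3.7) it follows that

$$\mathcal E(p'):=\int\big(\bar E-\partial_3\bar\zeta+|\nabla'\bar\zeta|+E-E_{\mathcal R}+1_{u\ne\tilde u}\big)\,dx_3$$

has integral at most $c\sqrt\eta\,L^{n-1}$.

Let $Q'$ be a centered horizontal cube whose side is a small universal multiple of $L$. As in the maximal function argument of [2], we call $p'\in Q'$ *good* if $\mathcal E(p')$ and the maximal function of $\mathcal E$ at $p'$ are at most $\eta^{1/4}$, and if on the line through $p'$

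$$\int E+|\zeta-\bar\zeta|\,dx_3\le C,\qquad\int|\bar\zeta-\operatorname{sign}x_3|\,dx_3\le o(L).$$

Since $|\nabla\zeta|\le cE$, for small $\eta$ at least half of $Q'$ is good.

On a good line the negative variation of $\bar\zeta$ is less than $1/4$. Choose heights $H^-<H^+$ at which $\bar\zeta=-1/2$ and $\bar\zeta=1/2$, and call the corresponding points $p^-,p^+$. Then $H^\pm=o(L)$. Further, $\bar\zeta\ge1/4$ above $H^+$, $\bar\zeta\le-1/4$ below $H^-$, and $|\bar\zeta|\le3/4$ in between. As $\zeta\in\{0,\pm1\}$ wherever $W<1$, the function $\chi_{p'}:=1_{x_3>H^+}-1_{x_3<H^-}$ obeys

$$\int|\zeta-\chi_{p'}|+|\bar\zeta-\chi_{p'}|\,dx_3\le C.\tag{4.1}$$

Let $t(p'):=1+H^+-H^-$. We claim that on a good line

$$\big|\{x_3:\ |x_3-H^+|\le Ct(p'),\ |G_ge_3|\le3\beta/4\}\big|\ge t(p')/C.\tag{4.2}$$

Where $|(S_z,S_h)(\nabla u)|\in[c_0/3,2c_0/3]$ we have $\nabla u\notin\mathcal R$ and $W\ge(1+|\nabla u|^2)/c$, so that $|\nabla S(\nabla u)|\le c(E-E_{\mathcal R})$. For small $\eta$ this interval cannot be crossed on a good line. By (3.4), at each point with $W<1$ and $\zeta=0$ the nearest well has $G_ge_3=0$. By (4.1), the set in (4.2) has measure at least $t(p')-C$.

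Moreover, by (4.1), $S_ge_3$ passes from $-\beta/2$ to $\beta/2$ within distance $C$ of $[H^-,H^+]$. Since $\int E\,dx_3\le C$, this takes a length of at least $1/C$. The set where $|G-S(\nabla u)|>\beta/4$ has length at most $C/M$. Thus the measure in (4.2) is also at least $1/C$, and the claim follows.

*Step 2.* We show that there are rotations $R^\pm=\mathrm{Id}+o(1)$ such that all good $p',q'$ satisfy

$$\big|\tilde u(p^\pm)-\tilde u(q^\pm)-R^\pm U^\pm(p^\pm-q^\pm)\big|\le C\varrho(|p'-q'|),\qquad\varrho(s):=\log(2+s)+\sqrt{s/M}.\tag{4.3}$$

Estimate $\bar\zeta(q',\cdot)-\bar\zeta(p',\cdot)$ by integrating $\nabla'\bar\zeta$ along segments. The maximal function bound and (4.1) give, for $s\le L/8$,

$$s^{1-n}\int_{|q'-p'|<s}\int|\bar\zeta(q',x_3)-\chi_{p'}(x_3)|\,dx_3\,dq'\le C+c\eta^{1/4}s.\tag{4.4}$$

Comparing two good points yields $|H^\pm(p')-H^\pm(q')|\le C+|p'-q'|$.

Let $s_0\le s\le L/8$, with $s_0=C$ large. By (4.4) the mean of $1-\bar\zeta$ over $B(p^++se_3,s/2)$ is at most $c\eta^{1/4}$. Write $\bar E=(\bar E-\partial_3\bar\zeta)+\partial_3(\bar\zeta-1)$ and integrate against a cutoff. This shows that $B(p^++se_3,s/4)$ carries energy at most $c\eta^{1/4}s^{n-1}$.

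Fix a small universal $\theta$. For a universal $\eta$, which is now fixed, Lemma 3.4 applies. We obtain affine maps $A_s$ with $|\tilde u-A_s|\le C(1+\sqrt{s/M})$ on all but a fraction $2\theta$ of $B(p^++se_3,\kappa s/4)$.

Consider two such balls whose centers and radii differ by at most a tenth of the radius. The two affine maps differ by at most $C(1+\sqrt{s/M})$ on a set of measure $s^n/c$, and hence on all of $B(p^+,2s)$. Summing along a geometric sequence of radii, down to $s_0$ and up to $L/8$, gives

$$|A_s(p^+)-\tilde u(p^+)|+s|\nabla A_s-\nabla A_{L/8}|\le C\varrho(s).$$

For two good points we compare their maps at $s=s_0+c|p^+-q^+|$ and at $s=L/8$, which is possible because $Q'$ is small. This proves (4.3), with $R^+U^+:=\nabla A_{L/8}$ for one fixed good point. The convergence $u_j\to u_0$ gives $R^+\to\mathrm{Id}$. The lower side is treated in the same way.

*Step 3.* We fix the thickness of the layer and prove that it is flat.

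For dyadic $t\in[1,L]$ let $X:=\min\{Mt,L/t\}^{1/2000}$. The sum of $X^{-1/10}$ over all these $t$ is at most $c$. Hence for some $t$ the good $p'$ with $t/2<t(p')\le t$ have measure at least $X^{-1/10}L^{n-1}/c$. Let $\mathcal G$ be the set of the corresponding points $p^+$. Since $t=o(L)$, we have $X\ge M^{1/2000}$ for large $j$. Thus $X$ can be assumed to exceed any constant $C$.

By (4.3), $F:=R^+U^+-R^-U^-$ obeys $|F(p-q)|\le C(t+\varrho(|p'-q'|))$ on $\mathcal G$. Since $F\to2\beta e_g\otimes e_3$, its row $g$ provides a linear form $l=o(1)$ with

$$|p_3-q_3-l(p'-q')|\le C(t+\varrho(|p'-q'|)).$$

So the linear map $\xi'\mapsto F\xi$, where $\xi:=\xi'+l(\xi')e_3$, oscillates by at most $C(t+\varrho(L))$ on the projection of $\mathcal G$. In view of the measure of this projection, its norm is at most $\epsilon_1:=CX^{1/10}(t+\varrho(L))/L$. Therefore

$$4\beta|\xi_g\,l(\xi')|=\big||U^+\xi|^2-|U^-\xi|^2\big|\le C\epsilon_1|\xi'|^2\quad\text{for all }\xi',$$

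which implies $|l|\le C\epsilon_1$.

We replace $\tilde u$ and $R$ by $(R^+)^T\tilde u$ and $(R^+)^TR$, and set $w:=\tilde u_y-y$, with components $z,g,\dots$. Then we divide all lengths by $t$. The cube now has side $\bar L:=L/t\ge X^{2000}$. By (4.3) and the concavity of $\varrho$, for $p,q\in\mathcal G$ with $|p'-q'|\le s$,

$$|p_3-q_3|+|w(p)-w(q)|\le CX^{1/10}\big(\log(2+s)+X^{-1000}\sqrt s\big).\tag{4.5}$$

Write $\langle\cdot\rangle:=\bar L^{1-n}\int\cdot$, and $P=P(\nabla u)$. From (3.6) and (3.7),

$$\langle\gamma^2\rangle\le CX^{-2000},\qquad\langle|\nabla P|\rangle+\langle|P-G|^2\rangle\le C.\tag{4.6}$$

*Step 4.* Let $\mathcal N(s)$ be the $s$-neighborhood of $\mathcal G$, and $\Delta:=|\nabla_xw-G|$. We show that for $X^{1/5}\le s\le\bar L^{0.99}$

$$\mathcal D(s):=\langle1_{\mathcal N(s)}\Delta\rangle\le C\big(X^{-20}s^{3/4}+s^{3/2}\bar L^{-1/2}\big),\tag{4.7}$$

and that

$$\langle1_{\mathcal N(CX)}\,\mu[u]\rangle\ge X^{-1/10}/C.\tag{4.8}$$

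Let $e$ be a horizontal direction and $s\le\ell\le\min\{\bar L,X^{40}s^{3/2}\}$. Tile the horizontal space by boxes of length $\ell$ in the direction $e$ and width $s$ in the others. For each box take the smallest parallel $n$-dimensional box containing the points of $\mathcal G$ above it, if there are any, and enlarge it by $s$ in all directions.

By (4.5) the resulting tube has cross-section of diameter at most $Cs$, and the values of $w$ on its two ends differ by at most $Cs$. Thus the integral of $\partial_ew$ over the tube is bounded by $Cs^n$. There are at most $C\bar L^{n-1}/(\ell s^{n-2})$ tubes, so the sum $\chi$ of their indicator functions satisfies

$$1_{\mathcal N(s)}\le\chi\le C1_{\mathcal N(C\ell)},\qquad\langle\chi\rangle\le Cs,\qquad|\langle\chi\,\partial_ew\rangle|\le Cs^2/\ell.\tag{4.9}$$

Take first for $e$ a $y$-direction $e_\alpha$, and take $\ell$ maximal. Since $|RU(G)e_\alpha|=1$,

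$$|\partial_\alpha\tilde u-e_\alpha|^2=|\partial_\alpha\tilde u|^2-1-2\partial_\alpha w_\alpha\le C\gamma-2\partial_\alpha w_\alpha .$$

Hence $\langle1_{\mathcal N(s)}|\partial_\alpha\tilde u-e_\alpha|^2\rangle\le C(X^{-1000}\sqrt s+s^2/\ell)$. Further, $\partial_iw_\alpha=e_\alpha\cdot\partial_i\tilde u$ and $G=S(RU(G))$, so $\Delta\le C(\gamma+\sum_\alpha|\partial_\alpha\tilde u-e_\alpha|)$. The Cauchy–Schwarz inequality gives (4.7).

Take next $e=\tau$, $s=X^{1/5}$ and $\ell=X$. Multiply (3.3) by $\chi$ and use (4.2). We obtain

$$\Lambda\langle\chi\mu[u]\rangle\ge X^{-1/10}/C-CX^{-3/5}-C\mathcal D(CX),$$

which proves (4.8).

*Step 5.* We iterate over the scales. For a large constant $N$ let

$$a_k:=CXN^k,\qquad s_k:=X^5a_k^{1.01},$$

and consider only those $k$ with $a_k\le\bar L^{0.94}$. Let $\mathcal M_k$ be the set of all $q$ such that $|q-p|\le s_k$ and $|z(q)-z(p)|\le a_k$ for some $p\in\mathcal G$. We claim that

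$$m_k:=\langle1_{\mathcal M_k}\mu[u]\rangle\ge X^{-2}a_k^{0.99}.\tag{4.10}$$

For $k=0$ this follows from (4.8), since $z$ is Lipschitz.

To pass from $k$ to $k+1$, write $s=s_k$. Choose a maximal family of points $p_i\in\mathcal G$ with horizontal distances at least $s$, and set $z_i:=z(p_i)$. By (4.5), $\mathcal M_k$ is covered by the sets $B(p_i,3s)\cap\{|z-z_i|\le2a_k\}$. Let $\varphi_i$ be cutoffs between $B(p_i,3s)$ and $B(p_i,4s)$, and define

$$\mathcal I(a):=\sum_i\big\langle\varphi_i\,f(|z-z_i|/a)\,\mu[u]\big\rangle,\qquad2a_k\le a\le a_{k+1}/2 .$$

Then $\mathcal I(2a_k)\ge m_k$ and $\mathcal I(a_{k+1}/2)\le cm_{k+1}$.

On each slice $y=\text{const}$ the 2-form $\varphi_if(|z-z_i|/a)\,(v-v_i)\cdot\omega$ has compact support. Its differential

$$\varphi_if\,\mu+\varphi_i\frac{f'}{a|z-z_i|}\Theta_{z-z_i}+f\,d\varphi_i\wedge(v-v_i)\cdot\omega$$

therefore has integral zero. We replace $\nabla_xz$ by $G_z$, at the price of $C\Delta$, and use (2.1) and $f'\le0$. This gives

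$$a\mathcal I'(a)\ge\sigma\mathcal I(a)-C\mathcal D(5s)-C\frac as\mathcal V,\qquad\mathcal V:=\sum_i\big\langle1_{B(p_i,4s)}1_{|z-z_i|\le2a}|G_z|^2\big\rangle.\tag{4.11}$$

To bound $\mathcal V$, let $T_a(\xi):=\xi(1+|\xi|^2/a^2)^{-1/2}$. Then $|T_a|\le a$ and $0\le DT_a\le1$, and $DT_a\ge1/c$ for $|\xi|\le2a$. Hence

$$1_{|z-z_i|\le2a}|G_z|^2\le c\,P_z:\nabla_x\big[T_a(z-z_i)\big]+C(\Delta+|P-G|).$$

Multiply by cutoffs between $B(p_i,4s)$ and $B(p_i,5s)$, integrate by parts, and use (4.6). We obtain $\mathcal V\le C(a+\sqrt s+\mathcal D(5s))$.

By (4.7) and $\bar L\ge X^{2000}$, the two error terms in (4.11) are together at most

$$C_N\big(X^{-20}s^{3/4}+s^{3/2}\bar L^{-1/2}+a_k^2/s+a_k/\sqrt s\big)\le C_NX^{-5/2}a_k^{0.99}.$$

Integrating (4.11) now yields

$$m_{k+1}\ge\frac{N^\sigma}c\big(m_k-C_NX^{-5/2}a_k^{0.99}\big).$$

Since $\sigma>0.99$, (4.10) follows on choosing first $N$ and then $M$ large.

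For the last $k$, (4.10) gives $\langle\mu[u]\rangle\ge X^{-2}(\bar L^{0.94}/N)^{0.99}\ge\bar L^{0.9}$. The mean of $\mu[u]$ over the cube is therefore at least $\bar L^{-1/10}\ge\varepsilon_j^{1/10}$. □

## 5 Confinement of the needles

By (3.2) the flux $\omega$ cannot cross the level sets of $h$. Since $\mu$ is an exact form, there can be almost no $\mu$ inside the cage. To make this precise we must control the rotation everywhere, including the regions occupied by minority phases. We first state the estimate, then reduce it to a rigidity result (Lemma 5.2), and finally prove the theorems. In this section constants may depend on all parameters.

**Proposition 5.1.** *There is $\eta_2>0$ with the following property. Let $0<\rho\le\eta_2$ and $u_*(p):=(x,y+\rho w_*(x/\rho))$. If $\varepsilon_j\to0$, $u_j\to u_*$ in $L^1(B_1)$ and $I_{\varepsilon_j}[u_j,B_1]\le\eta_2$, then for some cube $Q$ centered at $0$ and large $j$*

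$$\int_Q\mu[u_j]\le C\varepsilon_j^{1/8}.$$

*Proof.* For $|x|\ge C\rho$ the map $u_*$ is the linear map $U^0:=U(G^0)$. By Lemmas 3.2 and 3.4 and by (3.7), there are affine maps $A_j$ with $\nabla A_j\in O(n)U^0$ and $|\tilde u_j-A_j|\le C\sqrt{\varepsilon_j}$ outside a small fraction of $B_\kappa$. Necessarily $A_j\to U^0$. After composing with rigid motions which tend to the identity, we may assume $A_j=U^0$.

Since $U(G)(U^0)^{-1}=U(G-G^0)$, Lemma 5.2 applies to a rescaling of $\tilde u_j\circ(U^0)^{-1}$, with $\epsilon=C\sqrt{\varepsilon_j}$. Hence on a ball $B$ around $0$, independent of $\rho$, there is a field $R'$ with values in $SO(m)$ such that

$$\int_B\big|\nabla\tilde u_j-\operatorname{diag}(\mathrm{Id},R')\,U(G)\big|\le C\varepsilon_j^{1/8}.\tag{5.1}$$

Write $\tilde u=\tilde u_j$ and $w:=\tilde u_y-y$, and let $d\tilde u_y$ be the wedge product of the differentials of the last $m$ components. Let $\chi:=f(|\tilde u_y|/2\rho)$. Let $\varphi\ge0$ be smooth, with $\varphi=0$ below $\rho/3$ and $\varphi=1$ above $2\rho/3$.

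Since $\tilde u_j\to u_*$ uniformly, $\chi\varphi(h)$ is compactly supported in $B$ and equals $1$ on a fixed cube around $0$. Stokes' theorem for $\chi\varphi(h)\,(v\cdot\omega)\wedge d\tilde u_y$ gives

$$\int_B\chi\,\big[\varphi(h)\,\mu+\varphi'(h)\,dh\wedge(v\cdot\omega)\big]\wedge d\tilde u_y=0 .$$

If $\nabla\tilde u=\operatorname{diag}(\mathrm{Id},R')U(G)$, then $dw=G\,dx$ modulo the differentials of the components of $\tilde u_y$, and $dx\wedge d\tilde u_y$ is the volume form. By (3.2) the integrand then equals $\chi\varphi(h)\mu(G)$. The assertion follows from (5.1). □

The next lemma uses that $U(G)$ preserves lengths in the $y$-directions, while $U(G)^{-T}$ preserves them in the $x$-directions. As in [7, 5, 13], degree theory gives access to the inverse map. We write $D_s:=B^3_s\times B^m_s$.

**Lemma 5.2.** *For each $\Lambda_0$ there are $\theta,C>0$ with the following property. Let $u:D_1\to\mathbb R^n$ have Lipschitz constant at most $\Lambda_0$, and let $R\in SO(n)$ and $|G|\le\Lambda_0$ be measurable fields. Let $\epsilon\le\theta$. Assume that $\gamma:=|\nabla u-RU(G)|$ has integral at most $\epsilon$, and that $|u(p)-p|\le\epsilon$ outside a set of measure $\theta$. Then*

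$$\int_{D_{1/64}}\sum_{i=1}^3|Re_i-e_i|^2\le C\sqrt\epsilon.$$

*Proof.* The Lipschitz bound gives $|u(p)-p|\le C\theta^{1/n}$ everywhere.

*Step 1.* Let $A$ be the set of $x\in B^3_{1/4}$ whose slice meets the exceptional set in measure at most $\sqrt\theta$. Then $|B^3_{1/4}\setminus A|\le\sqrt\theta$. Put $H:=A\times B^m_{1/2}$.

For $p\in H$, consider the nonexceptional points $q$ of the same slice with $(u(p)-p)\cdot(p-q)\ge0$. They have measure at least $1/C$, and for almost all such pairs

$$|u(p)-p|^2+|p-q|^2\le|u(p)-q|^2\le\Big(|p-q|+\epsilon+\int_{[p,q]}\gamma\Big)^2 .$$

Averaging in $q$ and integrating in $p$ gives

$$\int_H|u(p)-p|^2\le C\epsilon.\tag{5.2}$$

*Step 2.* The degree of $u$ on $D_{3/4}$ is one, and $|\det\nabla u-1|\le C\gamma$. By the area formula, $\int_{D_{3/4}}(\#u^{-1}-1)\le C\epsilon$. Let $H'$ be the set of points of $u(H)$ with only one preimage.

Let $Y\subset B^m_{1/4}$ be measurable. For each $x\in A$ the image of $B^m_{1/2}$ under $u_y(x,\cdot)$ contains $Y$, and the Jacobian of this map is at most $1+C\gamma$. Hence $|H\cap u_y^{-1}(Y)|\ge|A||Y|-C\epsilon$, and so

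$$|H'\cap(\mathbb R^3\times Y)|\ge|A||Y|-C\epsilon .$$

Now let $Y$ be the set of points of $B^m_{1/4}$ whose slice of $H'$ misses more than $\frac12|B^3_{1/32}|$ of $B^3_{1/4}$. Every slice of $H'$ lies in the ball of radius $\frac14+C\theta^{1/n}$. For small $\theta$ it follows that $|Y|\le C\epsilon$.

*Step 3.* For $\xi\in D_{3/4}$ define

$$s(\xi):=\sum_{u(p)=\xi}\operatorname{sign}\det\nabla u(p)\,\big(u_x(p)-x\big).$$

By (5.2), $\int_{H'}|s|\le C\sqrt\epsilon$. The area formula and $\operatorname{div}\operatorname{cof}\nabla u=0$ give, for $i,k\le3$ and $\varphi\in C^1_c(D_{3/4})$,

$$-\int s_k\partial_i\varphi=\int\varphi(u)\big(\delta_{ik}\det\nabla u-(\operatorname{cof}\nabla u)_{ik}\big)=\int\varphi(u)\big(\delta_{ik}-R_{ik}+O(\gamma)\big).\tag{5.3}$$

Thus the symmetric part of $D_xs$ is bounded below by $-\nu\,\mathrm{Id}$, where $\nu$ is a measure of mass at most $C\epsilon$.

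Suppose first that $s$ and $\nu$ are smooth. Let $\xi\in D_{1/16}$ with $\xi_y\notin Y$ and $s(\xi)\neq0$. Let $\xi'$ lie in the same three-dimensional slice, within distance $1/32$ of $\xi+s(\xi)/(8|s(\xi)|)$. Integration along the segment gives

$$\tfrac12|s(\xi)|\le|s(\xi')|+\int_{[\xi,\xi']}\nu .$$

At least half of these $\xi'$ belong to $H'$. Averaging over them and integrating in $\xi$,

$$\int_{D_{1/16}\cap\{\xi_y\notin Y\}}|s|\le C\int_{H'}|s|+C\epsilon .$$

By mollification this also holds without smoothness. The slices in $Y$ contribute at most $C\epsilon$, since $|s|\le\#u^{-1}$. Therefore $\int_{D_{1/16}}|s|\le C\sqrt\epsilon$.

It remains to take the trace in (5.3), with a cutoff between $D_{1/32}$ and $D_{1/16}$, and to use $|Re_i-e_i|^2=2(1-R_{ii})$. □

*Proof of Theorem 1.1.* Take $\eta$ from Proposition 4.1. Choose $\beta\le\eta$ and $d$ so that the bound in Proposition 3.1 is at most $2+\eta/2$. Then fix $\vartheta,\delta,r$ and finally $M$. We label the wells so that $U_1=U^+$ and $U_2=U^-$.

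The density $W$ is smooth near $K$ and positive elsewhere. By a partition of unity and averaging over $SO(n)$, we can replace it by a smooth frame-indifferent density lying between $W$ and $(1+\eta/8)W$. Propositions 4.1 and 5.1 remain true for a larger density, and

$$k^*(U^+,U^-,e_3)<2+\eta.\tag{5.4}$$

(i) Suppose that a periodic competitor $u$ has $I_\varepsilon[u,Q]\le2+\eta$. The maps $u_j:=u(j\,\cdot)/j$ converge to $u_0$, and have the same energy for $\varepsilon_j:=\varepsilon/j$. But $\mu[u_j]$ is bounded and vanishes for $|x_3|\ge1/j$. This contradicts Proposition 4.1. Hence $k^{\rm per}(U^+,U^-,e_3)\ge2+\eta$.

(ii) We begin with a general observation. Let $u$ be piecewise affine with $\nabla u\in K$, let $u_j\to u$, and let the energy densities converge weakly to a measure. By scaling, this measure gives mass at least $k^*s^{n-1}$ to each small, suitably oriented closed cube of side $s$ centered on a face. It therefore dominates $k^*\mathcal H^{n-1}\llcorner J_{\nabla u}$. If the limit of the total energies is at most $\int_{J_{\nabla u}}k^*$, the two measures coincide.

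By scaling and translation we may assume $\overline{B_1}\subset\Omega$. Let $u_*$ be as in Proposition 5.1, and suppose that $I'[u_*,\Omega]\le\int_{J_{\nabla u_*}\cap\Omega}k^*$. Then there is a sequence $u_j\to u_*$ whose energy densities converge to $k^*\mathcal H^{n-1}\llcorner J_{\nabla u_*}$.

This measure gives mass at most $C\rho^2$ to $\overline{B_1}$. For small $\rho$, Proposition 5.1 yields $\int_Q\mu[u_j]\le C\varepsilon_j^{1/8}$ on a cube $Q$ around $0$. Shrinking $Q$, we have $u_*=u_0+\text{const}$ on $Q$. By (5.4), Proposition 4.1 applies after rescaling, and gives $\int_Q\mu[u_j]\ge\varepsilon_j^{1/10}/C$. For large $j$ this is a contradiction.

(iii) Suppose that such a function $k$ exists. Consider a single planar interface which meets $\Omega$, and which meets $\partial\Omega$ in an $\mathcal H^{n-1}$-null set. Take an optimal sequence for $k^*$ in a cube containing $\overline\Omega$. By the observation in (ii), its energy in $\Omega$ tends to $k^*$ times the area of the interface in $\Omega$. Hence $k\le k^*$, which contradicts (ii). □

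*Proof of Theorem 1.2.* Take $n=13$ and the density $G\mapsto W(U(G))$, which is smooth and comparable to $\mathrm{dist}^2(G,\mathcal A)$. By Proposition 3.1, (5.4) holds for the three-dimensional problem as well. Propositions 4.1 and 5.1 apply to the maps $(x,y+w_j(x))$. The preceding proof can therefore be repeated. □

**Remark 5.3.** The sequences in Proposition 3.1 converge uniformly, and the lower bounds use only convergence in $L^1$. Both theorems thus remain true if $I'$ and $k^*$ are defined with convergence in $L^q$, for any $q\ge1$.

**Remark 5.4.** The separation condition of [5] requires each well to stretch some direction more than all the others do. It fails for $U^+$, because $G^+$ is an average of other gradients over the cross-section of a needle and $|U(G)\xi|$ is convex in $G$. Our argument does not decide whether that condition implies locality.
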